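\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[centering, margin=1.02in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The sixth and seventh moments of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give a short proof of the sixth moment bound of de Faveri and Pandey, and of the large value estimate behind it. The argument yields the stronger bounds
  \[
    \int_0^T |\zeta(\tfrac12+it)|^6\,dt \ll_\varepsilon T^{\frac54-\frac1{36}+\varepsilon}
    \qquad\text{and}\qquad
    \int_0^T |\zeta(\tfrac12+it)|^7\,dt \ll_\varepsilon T^{\frac43+\varepsilon}.
  \]
  We apply Atkinson's formula on intervals much shorter than usual. Its phase is then far from a pure square root, and the second derivative test supplies the saving that previously came from additive energy estimates.
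\end{abstract}

\maketitle

\section{Introduction}

The Lindel\"of hypothesis is equivalent to the statement that each of the moments
\[
  M_k(T) := \int_0^T |\zeta(\tfrac12+it)|^k\,dt
\]
is $O_{k,\varepsilon}(T^{1+\varepsilon})$. Hardy and Littlewood \cite{HL} established this for $k=4$, and Heath-Brown \cite{HB} showed that $M_{12}(T)\ll_\varepsilon T^{2+\varepsilon}$. H\"older's inequality then gives the exponent $\frac54$ for the sixth moment. This exponent stood from 1978 until de Faveri and Pandey \cite{dFP} lowered it to $\frac54-\frac1{60}$.

The purpose of this paper is to give a simpler proof of their theorem. The simplification also improves the exponent.

\begin{theorem}[Sixth moment bound]\label{thm:sixth}
  If $T\ge1$ and $\varepsilon>0$, then $M_6(T)\ll_\varepsilon T^{\frac54-\frac1{36}+\varepsilon}$.
\end{theorem}

It is obtained by interpolation from the next result.

\begin{theorem}[Seventh moment bound]\label{thm:seventh}
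  If $T\ge1$ and $\varepsilon>0$, then $M_7(T)\ll_\varepsilon T^{\frac43+\varepsilon}$.
\end{theorem}

As in \cite{dFP}, we work with large values. Write $N(T,V)$ for the greatest number of $1$-spaced points $t\in[T,2T]$ at which $|\zeta(\frac12+it)|\ge V$. The fourth and twelfth moments give
\begin{equation}\label{eq:classical}
  N(T,V)\ll_\varepsilon T^\varepsilon\min(TV^{-4},\,T^2V^{-12}),
\end{equation}
and the difficulty is to do better near $V=T^{1/8}$, where the two terms agree.

\begin{theorem}[Large value estimate]\label{thm:large}
  If $T,V\ge1$ and $\varepsilon>0$, then
  \[
    N(T,V)\ll_\varepsilon T^{\frac43+\varepsilon}V^{-7}.
  \]
\end{theorem}

The main estimate of \cite{dFP} is $N(T,V)\ll_\varepsilon T^{24/17+\varepsilon}V^{-128/17}$ for $T^{7/60}\le V\le T^{5/38}$. The ratio of our bound to theirs is $(V^{27}/T^4)^{1/51}$, and $\frac5{38}<\frac4{27}$, so Theorem \ref{thm:large} contains it in its whole range. In \S\ref{sec:moments} we also recover their power saving for all moments with $4<k\le12$.

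\subsection{On earlier work}

Heath-Brown \cite{HB} detected large values of zeta through the second moment on intervals of length $G\approx V^2$. He expanded this moment by Atkinson's formula \cite{At} and applied the Hal\'asz--Montgomery method, together with subdivision in the manner of Huxley \cite{Hu}. De Faveri and Pandey keep this choice of $G$. After duality and Poisson summation they reach a bilinear form, which they estimate by H\"older's inequality with a fourth power. This leads to the additive energy of the set of large values, which they bound by adapting an argument of Guth and Maynard \cite{GM}. They use Iwaniec's theorem \cite{Iw} on the fourth moment in short intervals to limit clustering.

We take from \cite{dFP} the sequence of duality, Poisson summation and H\"older's inequality, as well as the use of Iwaniec's theorem. What is new is the choice $G=T^{1/6}$, which is far below $V^2$. This magnifies the difference between Atkinson's phase and a square root. In \cite{dFP} that difference is a perturbation to be kept small, and here it is the source of the saving. (The relevant quadratic term is visible in the oscillatory integral of \cite[\S6]{dFP}, but is not used there as a source of saving.)

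As a result we need no energy bounds, and so no count of lattice points near curves \cite[\S4]{dFP}. We also dispense with the truncation of the phase and the removal of maxima \cite[\S7]{dFP}, the averaging of oscillatory integrals over the dual variable, and the pigeonholing over multiplicities and sizes.

The idea that nonlinearity of a phase forces cancellation in bilinear forms over sparse sets is familiar in harmonic analysis. See Cohen and Dyatlov \cite{CD} for uncertainty principles with nonlinear phases, and Dyatlov and Zahl \cite{DZ} for the route through additive energy. In another direction, Miao and Zhang \cite{MZ} have improved the sixth and twelfth moments of Dirichlet $L$-functions to prime power moduli. Finally, a proof of the Riemann hypothesis with a Lean formalization was announced in November 2026 \cite{Al}; see \cite{Hol} for a partial account. The Riemann hypothesis implies Theorems \ref{thm:sixth}--\ref{thm:large}, but that argument is far more involved, and we make no use of it.

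\subsection{Atkinson's sums on sparse sets}

The phase in Atkinson's formula is
\begin{equation}\label{eq:f}
  f(t,z) := 2t\sinh^{-1}\sqrt{\frac{\pi z}{2t}}+\sqrt{2\pi zt+\pi^2z^2}.
\end{equation}
Call a measurable set $E\subset\mathbb R$ \emph{$(\delta,H)$-sparse} if $|E\cap J|\le\delta|J|$ for every interval $J$ of length at least $H$. Our key estimate is the following.

\begin{theorem}[Mean value on sparse sets]\label{thm:sparse}
  Let $T$ be sufficiently large, $1\le M\le T^{1/7}$, and $1\le N\le T^{2/3}(\log T)^3$. Let
  \begin{equation}\label{eq:D}
    D(t) := (TN)^{-1/4}\sum_{N\le n\le 2N}a_ne^{if(t,n)},\qquad\text{where}\qquad \sum_n|a_n|^2\le N.
  \end{equation}
  Put $H:=\sqrt{MT}$ and $L:=MT^{5/6}$. Suppose that $E\subset[T,2T]$ is $(\delta,H)$-sparse, lies in an interval of length $L$, and satisfies $|E|\le\delta T^{5/6}$. Then for every $\varepsilon>0$,
  \[
    \Big(\int_E|D(t)|\,dt\Big)^2\ll_\varepsilon T^{\frac23+\varepsilon}|E|\,\big(1+M\delta^{\frac12}|E|^{\frac14}\big).
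  \]
\end{theorem}

The usual mean value theorem would give $M$ in place of the last bracket, so the gain comes from the factor $\delta^{1/2}|E|^{1/4}$. Only an $\ell^2$ bound on the coefficients is assumed, whereas the energy argument of \cite{dFP} depends on an $\ell^\infty$ bound.

\subsection{Notation}

The symbols $\ll$ and $\asymp$ have their usual meanings, and $A\prec B$ means that $A\ll_\varepsilon T^\varepsilon B$ for every $\varepsilon>0$. Lebesgue measure is denoted by $|E|$. Variables in subscripts denote partial derivatives. For a $C^1$ function $b$ on an interval, we put $\|b\|:=\|b\|_\infty+\|b'\|_1$, so that $\|b_1b_2\|\le\|b_1\|\|b_2\|$.

\section{Sketch of the proof}

This section is informal and is not used later. Take $V=T^{1/8}$. In view of Iwaniec's theorem, the configuration to be excluded consists of $T^{1/2}$ large values, about $T^{1/2}$ apart.

The second moment on intervals of length $G$ detects these points for any $G$ somewhat smaller than $V^2$, and it is governed by sums \eqref{eq:D} of length $N\approx T/G^2$. Whichever $G$ we pick, the mean value theorem for these sums returns the classical bound $TV^{-4}$. We are therefore free to choose the $G$ for which that theorem is easiest to beat, and we take $G=T^{1/6}$.

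Thicken each point to an interval of length $G$, restrict to a block of length slightly more than $T^{5/6}$, and rescale the block to $[0,1]$. We obtain a set $E$ made of $T^{1/3}$ intervals of length $T^{-2/3}$, spaced $T^{-1/3}$ apart. Duality and Poisson summation lead to bilinear forms
\[
  B=\int_E\int_E\gamma_1(x)\gamma_2(y)e^{i(Xxy+Y\psi(x,y))}\,dx\,dy,\qquad X\approx T^{2/3},\quad Y\approx T^{1/3},
\]
with $|\gamma_j|\le1$ and $\psi_{xxyy}\approx1$. Plancherel's theorem suggests $B\ll X^{-1/2}|E|=T^{-2/3}$, and this is the bound to beat.

Apply H\"older's inequality in $y$ and expand the fourth power. The $y$-integral is small unless $|x_1+x_2-x_3-x_4|\ll Y/X$. Since $Y/X$ is the spacing of $E$, the first three variables confine $x_4$ to a set of measure $O(1/X)$. Moreover, for most such quadruples the phase has second derivative of size $Y$, so the $y$-integral is $O(Y^{-1/2})$. Hence
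\[
  B\ll|E|^{3/4}\big(|E|^3X^{-1}Y^{-1/2}\big)^{1/4}=T^{-2/3}\cdot T^{-1/24},
\]
whatever the additive structure of $E$. With the usual choice $G\approx V^2$ we would have had $Y\approx1$, and no saving.

\section{Preliminary lemmas}

We use two standard facts about oscillatory integrals.

\begin{lemma}[Derivative tests]\label{lem:vdc}
  Let $\phi$ be smooth and real on $[0,1]$, let $b\in C^1([0,1])$ and $\lambda>0$, and put $I=\int_0^1b(y)e^{i\phi(y)}\,dy$.
  \begin{enumerate}
    \item[(i)] If $|\phi'|\ge\lambda$ and $|\phi''|\le\lambda$ throughout, then $I\ll\|b\|\lambda^{-1}$.
    \item[(ii)] If $|\phi''|\ge\lambda$ throughout, then $I\ll\|b\|\lambda^{-1/2}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), integrate by parts once. Part (ii) is van der Corput's lemma \cite[Chapter VIII, \S1.2]{St}.
\end{proof}

Fix a non-negative $\varphi\in C_c^\infty((\frac12,3))$ which equals $1$ on $[1,2]$.

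\begin{lemma}[Stationary phase {\cite[Theorems 7.7.1 and 7.7.5]{Ho}}]\label{lem:sp}
  Let $p$ be smooth and real on $[\frac12,3]$, with $p^{(j)}\ll_j1$ for $j\ge1$. For $\lambda\ge0$ put $I=\int\varphi(\xi)e^{i\lambda p(\xi)}\,d\xi$.
  \begin{enumerate}
    \item[(i)] If $|p'|\gg1$, then $I\ll(1+\lambda)^{-2}$.
    \item[(ii)] If $p''<0$, $|p''|\gg1$ and $\lambda\ge1$, then
    \[
      I=\frac{\sqrt{2\pi}\,e^{-i\pi/4}\varphi(\xi_0)}{\sqrt{\lambda|p''(\xi_0)|}}\,e^{i\lambda p(\xi_0)}+O(\lambda^{-3/2}),
    \]
    where $\xi_0$ is the zero of $p'$. The main term is omitted if there is no such zero.
  \end{enumerate}
\end{lemma}

\section{A fourth moment bound for curved phases}

The next proposition takes the place of the energy bounds in \cite{dFP}.

\begin{proposition}[Fourth moment bound]\label{prop:L4}
  Let $\psi$ be smooth and real on $[-1,2]\times[0,1]$, with
  \begin{equation}\label{eq:psi}
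    |\psi_{xy}|,\ |\psi_{xxy}|,\ |\psi_{xyy}|\le3\qquad\text{and}\qquad\tfrac12\le\psi_{xxyy}\le3.
  \end{equation}
  Let $0<Y\le X/100$ and $0<h\le1$, and let $E\subset[0,1]$ be $(\delta,h)$-sparse. Let $b(x,y)$ be measurable, and $C^1$ in $y$ with $\|b(x,\cdot)\|\le1$ for each $x$. Then
  \[
    \int_0^1\Big|\int_Eb(x,y)e^{i(Xxy+Y\psi(x,y))}\,dx\Big|^4dy
    \ll\delta^2h\big(h+Y^{-\frac12}\big)|E|^2+\frac\delta X\Big(Y^{\frac12}+\log\frac2h\Big)|E|^3.
  \]
\end{proposition}

\begin{proof}
  For $\mathbf x=(x_1,x_2,x_3,x_4)\in E^4$, write
  \[
    \Delta:=x_1+x_2-x_3-x_4\qquad\text{and}\qquad Q:=(x_1-x_3)(x_2-x_3).
  \]
  On expanding the fourth power, the left-hand side becomes $\int_{E^4}I(\mathbf x)\,d\mathbf x$. Here $I(\mathbf x)$ is an integral as in Lemma \ref{lem:vdc}, with amplitude of norm at most $1$ and phase
  \[
    \phi(y)=X\Delta y+Y\big(\psi(x_1,y)+\psi(x_2,y)-\psi(x_3,y)-\psi(x_4,y)\big).
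  \]
  Let $u\in C^2([-1,2])$ be real. Adding and subtracting $u(x_1+x_2-x_3)$, we see from the mean value theorem that
  \[
    u(x_1)+u(x_2)-u(x_3)-u(x_4)=-Qu''(x')+\Delta u'(x'')
  \]
  for some $x',x''\in[-1,2]$. Taking $u=\psi_y(\cdot,y)$ and $u=\psi_{yy}(\cdot,y)$ gives
  \[
    |\phi'-X\Delta|\le3Y(|Q|+|\Delta|)\qquad\text{and}\qquad Y\big(\tfrac12|Q|-3|\Delta|\big)\le|\phi''|\le3Y(|Q|+|\Delta|).
  \]
  If $X|\Delta|>10Y|Q|$, it follows that $|\phi'|\ge\frac12X|\Delta|\ge|\phi''|$, so Lemma \ref{lem:vdc}(i) gives
  \begin{equation}\label{eq:first}
    I(\mathbf x)\ll(X|\Delta|)^{-1}.
  \end{equation}
  Otherwise $|\Delta|\le\frac1{10}|Q|$, so $|\phi''|\ge\frac15Y|Q|$ and Lemma \ref{lem:vdc}(ii) applies. Together with the trivial bound, we get in both cases
  \begin{equation}\label{eq:second}
    I(\mathbf x)\ll\kappa:=\min\big(1,(Y|Q|)^{-1/2}\big).
  \end{equation}

  Fix $x_1,x_2,x_3$ and let $r=h+10Y|Q|/X$. The $x_4\in E$ with $|\Delta|\le r$ have measure at most $2\delta r$, and for these we use \eqref{eq:second}. The others fall into $O(\log\frac2h)$ ranges $A<|\Delta|\le2A$ with $A\ge r$. Each range has measure $O(\delta A)$, so contributes $O(\delta/X)$ by \eqref{eq:first}. Since $|Q|\le1$, we obtain
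  \[
    \int_E|I(\mathbf x)|\,dx_4\ll\delta h\kappa+\frac\delta X\Big(Y^{\frac12}+\log\frac2h\Big).
  \]

  It remains to show that $\int_{E^3}\kappa\ll\delta(h+Y^{-1/2})|E|^2$. The triples with $|x_1-x_3|\le h$ or $|x_2-x_3|\le h$ have measure $O(\delta h|E|^2)$, and for these we use $\kappa\le1$. For the rest we use $\kappa\le(Y|Q|)^{-1/2}$, and integrate in $x_1$ and in $x_2$ by means of
  \[
    \int_{\substack{x\in E\\|x-x_3|>h}}\frac{dx}{|x-x_3|^{1/2}}\ll\sum_{A=h,2h,4h,\dots}\frac{\min(\delta A,|E|)}{A^{1/2}}\ll(\delta|E|)^{1/2}.
  \]
  They therefore contribute $O(\delta Y^{-1/2}|E|^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:sparse}}

We first compute the phase that Poisson summation will produce. Differentiating \eqref{eq:f} gives $f_z(t,z)=\pi\sqrt{1+2t/(\pi z)}$, and hence
\begin{equation}\label{eq:diff}
  f_z(t,z)-f_z(s,z)=\frac{2(t-s)}{\sqrt{z^2+2tz/\pi}+\sqrt{z^2+2sz/\pi}}.
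\end{equation}
For $t>s>0$, this has negative derivative in $z$ and decreases from $\infty$ to $0$. So for each integer $m\ge1$ the function
\[
  P(z):=f(t,z)-f(s,z)-2\pi mz
\]
has exactly one critical point $z>0$, which depends smoothly on $(t,s)$. Let $\Phi(t,s)=\Phi^{(m)}(t,s)$ be the value of $P$ there.

\begin{lemma}[The dual phase]\label{lem:dual}
  For $t>s>0$ we have $\Phi_{ts}=-\big((t-s)^2+4m^2ts\big)^{-1/2}$.
\end{lemma}

\begin{proof}
  At the critical point $z$, put $c=\sqrt{1+2t/(\pi z)}$ and $\tilde c=\sqrt{1+2s/(\pi z)}$. Then $c-\tilde c=2m$ and $t\tilde c^2-sc^2=t-s$. We have $f_{zt}(t,z)=1/(zc)$ and $f_{zz}(t,z)=-t/(z^2c)$, and likewise at $(s,z)$. Thus
  \[
    P''(z)=-\frac{t\tilde c-sc}{z^2c\tilde c},
  \]
  and $t\tilde c-sc>0$ because $P''<0$. From $P'(z)=0$ we get $\Phi_t=f_t(t,z)$ and $\partial z/\partial s=1/(z\tilde cP''(z))$, so
  \[
    \Phi_{ts}=\frac1{z^2c\tilde c\,P''(z)}=-\frac1{t\tilde c-sc}.
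  \]
  Finally, $(t\tilde c-sc)^2=(t-s)(t\tilde c^2-sc^2)+ts(c-\tilde c)^2=(t-s)^2+4m^2ts$.
\end{proof}

\subsection{Duality and Poisson summation}

Let $g:=\sqrt{T/N}\ge1$, and choose a measurable $\gamma$ with $|\gamma|=1$ and $\gamma D=|D|$. By Cauchy--Schwarz and Poisson summation,
\begin{equation}\label{eq:poisson}
  \Big(\int_E|D|\Big)^2\le\frac1g\sum_n\varphi\Big(\frac nN\Big)\Big|\int_E\gamma(t)e^{if(t,n)}\,dt\Big|^2
  =\frac1g\sum_{m\in\mathbb Z}\int_E\int_E\gamma(t)\overline{\gamma(s)}K_m(t,s)\,dt\,ds,
\end{equation}
where
\[
  K_m(t,s):=N\int\varphi(\xi)e^{i(f(t,N\xi)-f(s,N\xi)-2\pi mN\xi)}\,d\xi.
\]
By \eqref{eq:diff}, the phase of this integral has derivative
\[
  \frac{t-s}g\,\theta(\xi)-2\pi mN,\qquad\text{where}\qquad
  \theta(\xi):=2\bigg(\sqrt{\frac{\xi^2}{g^2}+\frac{2t\xi}{\pi T}}+\sqrt{\frac{\xi^2}{g^2}+\frac{2s\xi}{\pi T}}\bigg)^{-1}.
\]
For $\xi\in[\frac12,3]$ and $t,s\in[T,2T]$, both $\theta$ and $-\theta'$ are positive and $\asymp1$. All derivatives of $\theta$ with respect to $(\xi,t/T,s/T)$ are bounded, uniformly in $g\ge1$.

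Lemma \ref{lem:sp}(i) gives $K_0\ll N(1+|t-s|/g)^{-2}$, so the term $m=0$ contributes $O(N|E|)$ to \eqref{eq:poisson}. The terms $m$ and $-m$ are complex conjugates, so suppose that $m\ge1$. The derivative of the phase is then $mN(v\theta(\xi)-2\pi)$, where $v:=(t-s)/(m\sqrt{TN})$.

Let $C$ be a large constant. If $v\notin[1/C,C]$, we apply Lemma \ref{lem:sp}(i) with $\lambda=mN(1+|v|)$. Otherwise we apply Lemma \ref{lem:sp}(ii) with $\lambda=mN$. In either case
\begin{equation}\label{eq:Km}
  K_m(t,s)=\sqrt{N/m}\;w_m(t,s)e^{i\Phi^{(m)}(t,s)}+O\big(N^{-1/2}m^{-3/2}\big),
\end{equation}
where $w_m=\sqrt{2\pi}e^{-i\pi/4}\varphi(\xi_0)|v\theta'(\xi_0)|^{-1/2}$ if the equation $v\theta(\xi_0)=2\pi$ has a solution in $[\frac12,3]$. If it has none, then $w_m=0$ and the main term is absent.

The weight $w_m$ vanishes unless $1/C\le v\le C$. By the implicit function theorem, it is a smooth function of $(v,t/T,s/T)$ with bounded derivatives. It follows that $\|w_m(t,\cdot)\|\ll1$ on $[T,2T]$, and that $w_m$ vanishes on $E\times E$ unless $m\le M':=CL/\sqrt{TN}$. The error terms in \eqref{eq:Km} contribute $O(T^{-1/2}|E|^2)$ to \eqref{eq:poisson}, and $|E|\le T$. We conclude that
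\begin{equation}\label{eq:reduction}
  \Big(\int_E|D|\Big)^2\prec T^{2/3}|E|+\frac N{\sqrt T}\sum_{1\le m\le M'}\frac{B_m}{\sqrt m},
\end{equation}
where
\[
  B_m:=\int_E\Big|\int_E\gamma(t)w_m(t,s)e^{i\Phi^{(m)}(t,s)}\,dt\Big|\,ds.
\]

\subsection{Rescaling}

Choose $t_0$ with $E\subset[t_0,t_0+L]\subset[T,2T]$, and define $\rho>0$ by $(1+\rho)^2=1+L/t_0$. Then $\rho\asymp MT^{-1/6}=o(1)$. Substitute
\[
  t=t_0(1+\rho x)^2,\qquad s=t_0(1+\rho y)^2,\qquad x,y\in[0,1].
\]
Since $dt/dx=2\rho\sqrt{t_0t}\asymp L$, the image $E'\subset[0,1]$ of $E$ is $(O(\delta),h)$-sparse, where
\[
  h:=H/L=M^{-1/2}T^{-1/3},\qquad\text{and}\qquad|E'|\asymp|E|/L\le\delta/M.
\]
In the new variables, Lemma \ref{lem:dual} says that for $x>y$ we have $\Phi_{xy}=-X(1+\eta q^2)^{-1/2}$, with
\[
  X:=\frac{2\rho^2t_0}m,\qquad\eta:=\frac{\rho^2}{m^2},\qquad
  q:=\frac{t-s}{2\rho\sqrt{ts}}=\frac{x-y}2\Big(\frac1{1+\rho x}+\frac1{1+\rho y}\Big).
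\]
The last expression defines $q$ on all of $[-1,2]\times[0,1]$. Choose a smooth real $\psi$ on this rectangle with
\[
  \psi_{xy}=\frac{(1+\eta q^2)^{-1/2}-1}\eta=-\frac{(x-y)^2}2+O(\rho).
\]
The error term is $O(\rho)$ in the $C^2$ norm, since the same is true of $q-(x-y)$ and $\eta\le\rho^2$. In particular $\psi_{xxyy}=1+O(\rho)$, and \eqref{eq:psi} holds for large $T$. Put $Y:=\eta X$, so that
\[
  X\asymp\frac{M^2T^{2/3}}m,\qquad Y\asymp\frac{M^4T^{1/3}}{m^3},\qquad Y\le\frac X{100}.
\]

On the triangle $x>y$, which contains the support of $w_m$, the mixed derivative of $\Phi+Xxy+Y\psi$ vanishes. Hence $\Phi=-Xxy-Y\psi+A_1(x)+A_2(y)$ there, for some real functions $A_1$ and $A_2$. The function $A_2$ does not affect $B_m$. Let $b(x,y)$ be the complex conjugate of $\gamma(t)e^{iA_1(x)}w_m(t,s)L^{-1}\,dt/dx$, so that $\|b(x,\cdot)\|\ll1$. By H\"older's inequality, Proposition \ref{prop:L4}, and the bound $|E'|\ll\delta/M$,
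\begin{align*}
  B_m&\ll L^2|E'|^{3/4}\bigg(\int_0^1\Big|\int_{E'}b(x,y)e^{i(Xxy+Y\psi(x,y))}\,dx\Big|^4dy\bigg)^{1/4}\\
  &\prec L^2\delta^{1/2}|E'|^{5/4}\Big(h^2+\frac h{Y^{1/2}}+\frac{Y^{1/2}}{MX}+\frac1{MX}\Big)^{1/4}.
\end{align*}
The sum of the four terms in the last bracket is
\[
  \asymp\frac1{M\sqrt T}\Big(\frac1{T^{1/6}}+\Big(\frac mM\Big)^{3/2}+\frac1{m^{1/2}}+\frac m{M^2T^{1/6}}\Big)\ll\frac1{M\sqrt T}\Big(1+\frac mM\Big)^2.
\]
As $|E'|\asymp|E|/L$ and $L^{3/4}=M^{3/4}T^{5/8}$, we arrive at
\[
  B_m\prec\sqrt{\delta T(M+m)}\;|E|^{5/4}.
\]
The second term of \eqref{eq:reduction} is therefore
\[
  \prec N\delta^{1/2}|E|^{5/4}\sum_{1\le m\le M'}\sqrt{1+M/m}\ll N(M+M')\,\delta^{1/2}|E|^{5/4}.
\]
Since $N(M+M')\ll M(N+T^{1/3}N^{1/2})\prec MT^{2/3}$, this proves Theorem \ref{thm:sparse}.\qed

\section{Atkinson's formula and spacing of large values}

We quote three classical results on zeta, all of which are also used in \cite{dFP}. The first is Heath-Brown's consequence of Atkinson's formula, in the one case that we need.

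\begin{lemma}[Atkinson's formula {\cite[Lemma 1]{HB}, \cite[Theorem 7.2]{Iv}}]\label{lem:atkinson}
  Let $T$ be large, $G=T^{1/6}$, and $t\in[T,2T]$. Write $S_t(U,N):=\sum_{N\le n\le N+U}(-1)^nd(n)e^{if(t,n)}$. Then
  \[
    \int_{t-G}^{t+G}|\zeta(\tfrac12+iu)|^2\,du\ll G\log T+G\sum_N(TN)^{-1/4}\Big(|S_t(N,N)|+\frac1N\int_0^N|S_t(U,N)|\,dU\Big),
  \]
  where $N$ runs over the powers of $2$ in $[1,T^{2/3}(\log T)^3]$.
\end{lemma}

\begin{lemma}[Local means {\cite[Theorem 1.2]{Iv2}}]\label{lem:local}
  For $t\ge2$ and each integer $k\ge1$,
  \[
    |\zeta(\tfrac12+it)|^k\ll_k1+\log t\int_{t-1/3}^{t+1/3}|\zeta(\tfrac12+iu)|^k\,du.
  \]
\end{lemma}

\begin{proposition}[Short fourth moments {\cite[Theorem 4]{Iw}}]\label{prop:iwaniec}
  If $\sqrt T\le H\le T$ and $J_1,\dots,J_r\subset[T,2T]$ are disjoint intervals of length $H$, then
  \[
    \sum_{j\le r}\int_{J_j}|\zeta(\tfrac12+it)|^4\,dt\prec rH+T\sqrt{r/H}.
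  \]
\end{proposition}

The only role of Proposition \ref{prop:iwaniec} is to discard crowded intervals.

\begin{corollary}[Removing clusters]\label{cor:prune}
  Fix $\beta>0$. Let $T$ be large, $V\ge T^{1/9}$, and $\sqrt T\le H\le T$. Let $\mathcal T\subset[T+1,2T-1]$ be a $1$-spaced set on which $|\zeta(\frac12+it)|\ge V$. Then one can delete $\prec T^2H^{-2}V^{-4}$ points of $\mathcal T$ so that every interval $J$ with $|J|\ge H$ contains $O(T^\beta|J|V^{-4})$ of the remaining points.
\end{corollary}

\begin{proof}
  Increasing $H$ by a factor of at most $2$, we may cut $[T,2T)$ into intervals of length $H$. Delete the points of every such interval that contains more than $T^\beta HV^{-4}$ of them. What remains has the required property. If $R$ points were deleted from $r$ intervals, then $rH\le T^{-\beta}RV^4$. Apply Lemma \ref{lem:local} at the deleted points, and Proposition \ref{prop:iwaniec} to the $r$ intervals and their neighbours. This gives
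  \[
    RV^4\prec rH+T\sqrt{r/H}\le T^{-\beta}RV^4+\frac TH\sqrt{RV^4}.
  \]
  The first term on the right can be absorbed, so $RV^4\prec T^2/H^2$.
\end{proof}

\section{Large value estimates for zeta}

\begin{proof}[Proof of Theorem \ref{thm:large}]
  Fix $\beta>0$, and let $T$ be large in terms of $\beta$. By \eqref{eq:classical} we may assume that $T^{1/9}\le V\le T^{2/15}$. Set
  \[
    M:=V^3T^{-1/3}\in[1,T^{1/15}],\qquad G:=T^{1/6},\qquad H:=\sqrt{MT},\qquad L:=MT^{5/6}.
  \]
  Let $\mathcal T\subset[T,2T]$ be a $1$-spaced set on which $|\zeta(\frac12+it)|\ge V$. Our target for its cardinality is
  \[
    T^{4/3}V^{-7}=\frac T{MV^4}=\frac{T^2}{H^2V^4},
  \]
  which is at least $T^{2/5}$. We may therefore delete the $O(G)$ points within distance $G$ of $T$ or $2T$, and then the points removed by Corollary \ref{cor:prune}.

  We claim that every interval of length $L/2$ now contains fewer than
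  \[
    R:=\lceil T^{5/6+\beta}V^{-4}\rceil\le2T^{5/6+\beta}V^{-4}
  \]
  points of $\mathcal T$. This will leave $O(RT/L)=O(T^{4/3+\beta}V^{-7})$ points in all, which proves the theorem since $\beta$ is arbitrary.

  Suppose instead that distinct points $\tau_1,\dots,\tau_R\in\mathcal T$ lie in such an interval. Let
  \[
    \nu(t):=\#\{j:|t-\tau_j|\le G/2\}\qquad\text{and}\qquad E:=\{t:\nu(t)\ge1\}.
  \]
  Then $E\subset[T,2T]$ lies in an interval of length $L$, and $|E|\le\int_E\nu=GR$. Since $G\le H$, Corollary \ref{cor:prune} shows that $E$ is $(\delta,H)$-sparse for
  \[
    \delta:=C_0T^\beta GV^{-4},
  \]
  where $C_0\ge2$ is an absolute constant. In particular $|E|\le GR\le\delta T^{5/6}$, so $E$ satisfies the hypotheses of Theorem \ref{thm:sparse}.

  Lemma \ref{lem:local} gives $V^2\nu(t)\prec\int_{t-G}^{t+G}|\zeta(\frac12+iu)|^2\,du$. We insert Lemma \ref{lem:atkinson}, integrate over $t\in E$, and divide by $G$. By the divisor bound, we get
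  \[
    V^2R\prec|E|+\sup_D\int_E|D(t)|\,dt,
  \]
  where $D$ runs over the sums \eqref{eq:D} with $N\le T^{2/3}(\log T)^3$. The first term can be absorbed, as $|E|\le GR\le T^{-1/18}V^2R$. Theorem \ref{thm:sparse} now gives
  \[
    V^4R^2\prec T^{2/3}GR\,\big(1+M\delta^{3/4}T^{5/24}\big).
  \]
  By our choice of $M$,
  \[
    M\delta^{3/4}T^{5/24}\asymp T^{3\beta/4}\cdot MT^{1/3}V^{-3}=T^{3\beta/4}.
  \]
  Hence $R\prec T^{5/6+3\beta/4}V^{-4}$. For large $T$ this contradicts the definition of $R$, and the claim follows.
\end{proof}

\section{Moment bounds}\label{sec:moments}

\begin{proof}[Proof of Theorems \ref{thm:seventh} and \ref{thm:sixth}]
  The set of $t\in[T,2T]$ with $|\zeta(\frac12+it)|\ge V$ has measure at most $2N(T,V)$. Summing Theorem \ref{thm:large} over the powers of two $1\le V\ll T$ gives
  \[
    \int_T^{2T}|\zeta(\tfrac12+it)|^7\,dt\ll T+\sum_VV^7N(T,V)\prec T^{4/3}.
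  \]
  A dyadic sum over $T$ proves Theorem \ref{thm:seventh}. H\"older's inequality then gives
  \[
    M_6(T)\le M_4(T)^{1/3}M_7(T)^{2/3}\prec T^{11/9},
  \]
  and $\frac{11}9=\frac54-\frac1{36}$.
\end{proof}

For completeness we also treat the twelfth moment, following \cite[\S10]{dFP} and with the same two additional inputs.

\begin{corollary}[Twelfth moment bound]
  We have $M_{12}(T)\prec T^{2-\frac7{4713}}$. Consequently, for each $4<k\le12$ there is $\delta_k>0$ with $M_k(T)\prec T^{1+\frac{k-4}8-\delta_k}$.
\end{corollary}

The saving $\frac7{4713}=0.00148\ldots$ exceeds the saving $\frac{520}{445121}=0.00116\ldots$ of \cite{dFP}.

\begin{proof}
  By Bourgain's bound \cite{Bo}, only $V\prec T^{13/84}$ need be considered. By \cite[Lemma 5.1]{TY}, applied as in \cite{dFP} with the exponent pair $(\frac{64}{135},\frac{122}{243})$,
  \[
    N(T,V)\prec TV^{-6}+T^{\frac{593}{288}}V^{-\frac{3587}{288}}.
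  \]
  Combining this with Theorem \ref{thm:large}, we find that
  \[
    V^{12}N(T,V)\prec T^{\frac{27}{14}}+\min\big(T^{\frac43}V^5,\ T^{\frac{593}{288}}V^{-\frac{131}{288}}\big).
  \]
  The minimum is largest at $V=T^{209/1571}$, where it equals $T^{2-7/4713}$. Dyadic summation gives the first assertion, and interpolation with the fourth moment gives the second.
\end{proof}

\end{document}
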